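\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Fitting Distances by Tree Metrics within a Constant Factor\\ in Every $L_p$ Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Numerical taxonomy asks for a tree metric, or an ultrametric, that is closest in the
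$L_p$ norm to given distances on $n$ species. Constant approximation factors were known
for $p=1$ [Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup 2021] and for
$p=\infty$. For every other fixed $p$, including least squares, the best factor was
$O((\log n\log\log n)^{1/p})$ [Ailon and Charikar 2005].

We give a deterministic polynomial time algorithm whose approximation factor is bounded
by one absolute constant for all $p\ge1$, for both tree metrics and ultrametrics. For
$L_2$-fitting ultrametrics the factor is $21$. For $L_1$-fitting ultrametrics, and for
hierarchical correlation clustering, it is $10$, down from $25.7846$ [An, Kao, Lee and
Lee 2025]. We round the standard linear program, and we show that its integrality gap
does not tend to $1$ as $p$ grows.
\end{abstract}

\section{Introduction}

A phylogeny with lengths on its edges predicts a distance for each pair of species.
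Numerical taxonomy goes in the opposite direction: it starts from measured distances
and looks for the tree that predicts them best. Cavalli-Sforza and Edwards~\cite{CE}
posed this problem in 1967 with the sum of squared errors as the objective, and
Farris~\cite{Farris} later proposed the sum of absolute errors. When all species are
equally far from a root, the tree is a hierarchical clustering and its metric is an
\emph{ultrametric}, that is, a metric with $U(i,j)\le\max\{U(i,k),U(k,j)\}$.

\subsection{Tree fitting}

\noindent{\bf Problem:} $L_p$-fitting tree metrics (ultrametrics).\\
{\bf Input:} A set $S$ of $n\ge2$ species and a function
$\D:\binom S2\to\mathbb Q_{>0}$.\\
{\bf Desired output:} A tree metric (an ultrametric) $T$ on $S$ minimizing
$\|T-\D\|_p=\bigl(\sum_{e}|T(e)-\D(e)|^p\bigr)^{1/p}$.
\smallskip

The tree has positive edge lengths and may have vertices outside $S$. The case $p=1$
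for ultrametrics is a special case of the following problem~\cite{AC,HKM,CDKPT}.
\smallskip

\noindent{\bf Problem:} Hierarchical Correlation Clustering.\\
{\bf Input:} Weights $\delta^{(1)},\dots,\delta^{(\ell)}>0$ and edge sets
$E^{(1)},\dots,E^{(\ell)}\subseteq\binom S2$.\\
{\bf Desired output:} Partitions $P_1,\dots,P_\ell$ of $S$, each refining the next,
that minimize $\sum_t\delta^{(t)}\cdot(\text{number of disagreements at level }t)$.
A disagreement at level $t$ is a pair in $E^{(t)}$ that $P_t$ separates, or a pair
outside $E^{(t)}$ that $P_t$ keeps together.

\subsection{Our results}

\begin{theorem}\label{thm:main}
Let $p\ge1$ be a rational number given with the input. In deterministic polynomial
time, $L_p$-fitting ultrametrics can be approximated within a factor $\min\{11p,500\}$,
and $L_p$-fitting tree metrics within a factor $\min\{35p,1500\}$.
For $p=2$ the two factors can be taken to be $21$ and $66$. For $p=1$ they can be taken
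to be $10$ and $30+\varepsilon$, for any fixed $\varepsilon>0$.
\end{theorem}

\begin{theorem}\label{thm:hcc}
Hierarchical Correlation Clustering has a deterministic polynomial time
$10$-approximation algorithm.
\end{theorem}

Both theorems are proved by rounding the LP of Ailon and Charikar~\cite{AC}. Since
$L_\infty$-fitting ultrametrics is solvable exactly, one might hope for a rounding
whose factor tends to $1$ with $p$. No such rounding exists.

\begin{theorem}\label{thm:gap}
For every sufficiently large finite $p$, there are an instance $\D$ and a fractional
solution $d$ (Definition~\ref{def:lp}) such that $\|U-\D\|_p\ge1.1\cost_p(d)>0$ for
every ultrametric $U$.
\end{theorem}

\subsection{History of $L_p$ tree fitting}

Day~\cite{Day} proved NP-hardness for $L_1$ and $L_2$. For $L_\infty$, Farach, Kannan
and Warnow~\cite{FKW} found an optimal ultrametric in polynomial time. Agarwala et
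al.~\cite{ABFPT} then obtained a factor $3$ for tree metrics, through a reduction to
ultrametrics that is valid in every $L_p$ norm. For finite $p$, Ailon and
Charikar~\cite{AC} reached $O((\log n\log\log n)^{1/p})$ by region growing.

Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup~\cite{CDKPT} gave the first constant
factor for $L_1$, where the problems are APX-hard, and left $L_2$ as an open problem.
An, Kao, Lee and Lee~\cite{AKLL} lowered the constant for Hierarchical Correlation
Clustering from more than $1000$ to $25.7846$. To our knowledge, the bound
of~\cite{AC} has not been improved for any fixed $1<p<\infty$. Table~\ref{tab} compares
these results with ours.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}\hline
 & $L_1$ & $L_2$ & $L_p$, $1<p<\infty$\\\hline
Ultrametric, before & $25.7846$ & $O(\sqrt{\log n\log\log n})$ & $O((\log n\log\log n)^{1/p})$\\
Ultrametric, here & $10$ & $21$ & $\min\{11p,500\}$\\\hline
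Tree metric, before & $77.36$ & $O(\sqrt{\log n\log\log n})$ & $O((\log n\log\log n)^{1/p})$\\
Tree metric, here & $30+\varepsilon$ & $66$ & $\min\{35p,1500\}$\\\hline
\end{tabular}
\caption{Approximation factors in polynomial time.}\label{tab}
\end{table}

\subsection{Other related work}

Constant factors are also known when one counts the pairs whose distance changes, both
for ultrametrics~\cite{CFLM,CG} and for tree metrics~\cite{Kip}. A different line of
work bounds the fitting error by the average hyperbolicity of the input, instead of by
the optimum; see~\cite{Yim} and its references.

\subsection{Techniques}

The LP provides a metric $d_t$ for each level $t$, and these metrics shrink as $t$
grows. Like~\cite{CDKPT,AKLL}, we build clusters bottom-up, and we need the outer parts
of a cluster to be geometrically small. Those papers obtain this from a preclustering
of each level and a core stored with each cluster. We use neither.

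\paragraph{Average linkage.}
Our first algorithm is the average linkage rule of Sokal and Michener~\cite{SM}, run on
the LP distances with a fixed threshold $r$. On any cluster that it builds, the
integrated tail of a Lipschitz function halves with each step of length $r$. The proof
is a stopping argument in the style of John and Nirenberg~\cite{JN}. It follows that, at
every level, the algorithm pays at most $10$ times what the LP pays.

This comparison holds separately on the pairs $A\times B$ joined by each merge. All
these pairs receive the same output distance $u$, so we may weight level $t$ by
$p|t-u|^{p-1}$. That gives a factor $O(p)$ for $L_p$.

\paragraph{Removing the dependence on $p$.}
The obstacle for large $p$ is informally the following. Two clusters become close, but
by then each has absorbed other species that keep the average distance high. This can
happen again each time the clusters double in size. Our second algorithm lets the merge
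radius grow linearly with the size of the new cluster, measured in a local unit that
rarely changes. Whatever two clusters absorb then also buys the radius needed to merge
them. We analyze this algorithm with a distributional inequality of the ``good
$\lambda$'' kind introduced by Burkholder and Gundy~\cite{BG}.

\subsection{Organization of the paper}

Section~\ref{sec:lp} defines the LP and Section~\ref{sec:tail} proves the tail bound.
Sections~\ref{sec:hcc} and~\ref{sec:smallp} analyze average linkage, for Hierarchical
Correlation Clustering and for $L_p$. Sections~\ref{sec:alg} and~\ref{sec:analysis}
treat large $p$. Section~\ref{sec:red} completes the proof of Theorem~\ref{thm:main},
and Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}.

\section{LP definitions}\label{sec:lp}

We index the LP of~\cite{AC} by a real parameter.

\begin{definition}\label{def:lp}
A \emph{fractional solution} with \emph{levels} $\lambda_1<\dots<\lambda_\ell$ is a
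family $(d_t)_{t\in\mathbb R}$ of pseudometrics on $S$ with values in $[0,1]$ such that
$d_t$ is non-increasing in $t$ and constant on each $[\lambda_i,\lambda_{i+1})$. For
every pair $e\in\binom S2$ we require $d_t(e)=1$ if $t<\lambda_1$, and $d_t(e)=0$ if
$t\ge\lambda_\ell$. Let $Y_e$ be a random level with $\Pr[Y_e>t]=d_t(e)$, and put
\[
\cost_p(d)=\Bigl(\sum_e\E|Y_e-\D(e)|^p\Bigr)^{1/p}.
\]
\end{definition}

For fixed levels, minimizing $\cost_p(d)^p$ is a linear program. An ultrametric $U$
whose distances are levels gives the solution $d_t(e)=\mathbf 1[U(e)>t]$, of cost
$\|U-\D\|_p$.

For an edge set $E$, the \emph{charge} of a pair $e$ at $t$ is $d_t(e)$ if $e\in E$,
and $1-d_t(e)$ otherwise. The LP for Hierarchical Correlation Clustering has levels
$1,\dots,\ell+1$. It minimizes the sum over $t\le\ell$ of $\delta^{(t)}$ times the total
charge at $t$ for $E^{(t)}$.

For nonempty $A,B\subseteq S$ we write $d_t(A,B)$ for the \emph{average} of $d_t$ over
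$A\times B$, and $d_t(z,A)$ for $d_t(\{z\},A)$. These averages obey the triangle
inequality. We put $\Ball_t(z,x)=\{y\in S:d_t(z,y)\le x\}$ and $y_+=\max\{y,0\}$.
Expectations over finite sets are uniform, and Lipschitz means $1$-Lipschitz.

\section{Clusters built by short merges}\label{sec:tail}

An \emph{$r$-linkage} starts from singletons and visits the levels in increasing order.
At level $t$ it performs some merges, each of two current clusters $A,B$ with
$d_t(A,B)\le r$. It ends with the single cluster $S$.

All clusters that ever occur are \emph{nodes}; they form a binary tree. The set
$A\times B$ of pairs joined by a merge is a \emph{block}, and the blocks partition
$\binom S2$. For real $t$, let $P_t$ be the partition after all merges at levels at most
$t$. The output $U(i,j)$ is the level at which $i$ and $j$ are joined. It is an
ultrametric when the levels are positive.

\begin{lemma}\label{lem:tail}
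Let $A$ be a node of an $r$-linkage, created by time $t$. Let $f:A\to\mathbb R$ be
Lipschitz for $d_t$ with mean $\mu$, and put $T(\tau)=\E(f-\tau)_+$. Then
\[
T(\mu)\le r/2\qquad\text{and}\qquad T(\tau)\le T(\tau-r)/2\quad\text{for all }\tau\ge\mu.
\]
\end{lemma}

\begin{proof}
Since distances only shrink, every block inside $A$ has average $d_t$ at most $r$.
Hence a node $N\subsetneq A$ with sibling $N'$ has $d_t(N,N')\le r$, and every node
$N\subseteq A$ has $d_t(N,N)\le r$. Write $\mu_N$ for the mean of $f$ on $N$. Jensen's
inequality gives
\begin{equation}\label{eq:osc}
\E_N|f-\mu_N|\le r,\qquad \E_N|f-\mu_{N'}|\le r .
\end{equation}
In particular $T(\mu)=\frac12\E_A|f-\mu|\le r/2$.

Fix $\tau\ge\mu$, and consider the maximal nodes $N\subseteq A$ with $\mu_N>\tau$. They
are disjoint and differ from $A$. They cover all species with $f>\tau$, because
singletons are nodes. The parent of such an $N$ has mean at most $\tau$, so
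$\mu_{N'}\le\tau<\mu_N$. By \eqref{eq:osc} and the convexity of $y\mapsto\E_N|f-y|$, we
get $\E_N|f-\tau|\le r$.

The function $\psi(y)=2y_+-(y+r)_+$ satisfies $\psi(y)\le|y|-r$ for all $y$, and
$\psi(y)\le0$ for $y\le0$. Thus $\psi(f-\tau)$ has a non-positive sum on each maximal
node and is non-positive elsewhere. Averaging over $A$ gives $2T(\tau)-T(\tau-r)\le0$.
\end{proof}

\section{A 10-approximation for Hierarchical Correlation Clustering}\label{sec:hcc}

\subsection{The algorithm}

Algorithm~\ref{alg:avg} is an $r$-linkage with $r=11/80$. In addition, for every real
$t$, distinct clusters $A,B\in P_t$ satisfy $d_t(A,B)>r$.

\begin{algorithm}[ht]
\caption{Average-Linkage$(d)$}\label{alg:avg}
\begin{algorithmic}[1]
\State Start with all species as singleton clusters
\For{$t=\lambda_1,\dots,\lambda_\ell$}
  \While{two distinct clusters $A,B$ have $d_t(A,B)\le 11/80$}
    \State Merge $A$ and $B$ at level $t$
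  \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Tails on a product of two clusters}

\begin{lemma}\label{lem:product}
Let $A,B$ be nodes of an $r$-linkage, created by time $t$. Let $F:A\times B\to[0,8r]$ be
Lipschitz for $d_t$ in each argument, with mean $\mu$.
\begin{itemize}
\item[(a)] If $\mu\le r$, then $\E(F-4r)_+\le\frac{17}{128}\mu$.
\item[(b)] If $r\le\mu\le7r$, then $\E\min\{F,8r-F\}\ge\frac{47}{64}r$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. For an integer $j\ge2$, let $G_j$ be the function on
$[0,\infty)$ that is linear between consecutive integers, has values
\[
G_j(0)=0,\qquad G_j(i)=2^{i-j-1}\ \ (1\le i\le j),\qquad G_j(j+1)=5/4,
\]
and has slope $1$ beyond $j+1$. Its slopes are non-decreasing, so it is convex. We claim
that a Lipschitz $f\ge0$ with mean $x$ on $A$ or $B$ satisfies
\begin{equation}\label{eq:G}
T(j)=\E(f-j)_+\le G_j(x).
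\end{equation}
If $x\le1$, Lemma~\ref{lem:tail} gives $T(j)\le2^{-j}T(0)=2^{-j}x$. If $1\le x\le j$, it
gives $T(x+i)\le2^{-i-1}$ for all integers $i\ge0$, and \eqref{eq:G} follows because $T$
is convex. If $x\ge j$, then $T(j)=x-j+\E(j-f)_+$. The same argument for $-f$ bounds the
last term by $\max\{\frac12-\frac{x-j}4,\frac14\}$. This proves the claim.

Apply \eqref{eq:G} to $F(\cdot,b)$ for each $b\in B$. With $\varphi(b)=\E_aF(a,b)$, we
get $\E(F-4)_+\le\E_bG_4(\varphi(b))$. Now
\[
G_4(x)=\tfrac1{16}x+\tfrac1{16}(x-2)_++\tfrac18(x-3)_++\tfrac12(x-4)_++\tfrac14(x-5)_+ ,
\]
and $\varphi$ is non-negative and Lipschitz on $B$, with mean $\mu$. A second
application of \eqref{eq:G} yields
\[
\E(F-4)_+\le\Gamma(\mu):=\tfrac1{16}\mu+\tfrac1{16}G_2(\mu)+\tfrac18G_3(\mu)
+\tfrac12G_4(\mu)+\tfrac14G_5(\mu).
\]
The function $\Gamma$ is convex, with $\Gamma(0)=0$, $\Gamma(1)=17/128$ and
$\Gamma(4)=55/64$. This proves (a).

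For (b), replacing $F$ by $8-F$ if necessary, assume $1\le\mu\le4$. We have
$\min\{F,8-F\}=F-2(F-4)_+$. The concave function $\mu-2\Gamma(\mu)$ equals $47/64$ at
$1$ and $73/32$ at $4$, so it is at least $47/64$ in between.
\end{proof}

\subsection{Approximation factor}

\begin{lemma}\label{lem:block}
Fix a block of Algorithm~\ref{alg:avg}, a real number $t$, and any edge set $E$. The
number of pairs in the block on which $P_t$ disagrees with $E$ is at most $10$ times the
total charge at $t$ of the pairs in the block.
\end{lemma}

\begin{proof}
Here $4r=0.55$ and $8r=1.1$. Let $F=d_t$. Call $10$ times the charge of a pair, minus
$1$ if the pair is a disagreement, its \emph{surplus}. We show that the average surplus
is non-negative.

Suppose first that the block is joined by time $t$. Then $F$ has mean $\mu\le r$ on it.
The surplus is $10F$ on $E$ and $9-10F$ off $E$. For $F\in[0,1]$,
\begin{equation}\label{eq:surplus}
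\min\{10F,\,9-10F\}\ge2F-10(F-4r)_+ .
\end{equation}
By Lemma~\ref{lem:product}(a), the right side has mean at least
$(2-\frac{170}{128})\mu\ge0$.

Otherwise the block is a disjoint union of products $A\times B$ of distinct clusters of
$P_t$. Consider one of them, on which $F$ has mean $\mu>r$. The surplus is $10F-1$ on
$E$ and $10(1-F)$ off $E$. If $\mu\ge1-r$, the previous argument applies with $1-F$ in
place of $F$. If $r<\mu<1-r$, then $\mu\le7r$, and we use that the surplus is at least
$10\min\{F,8r-F\}-1$. By Lemma~\ref{lem:product}(b), its mean is at least
$10\cdot\frac{47}{64}\cdot\frac{11}{80}-1>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hcc}]
Run Algorithm~\ref{alg:avg} on an optimal LP solution. Apply Lemma~\ref{lem:block} with
$E=E^{(t)}$, multiply by $\delta^{(t)}$, and sum over blocks and levels.
\end{proof}

\section{From Hierarchical Correlation Clustering to $L_p$}\label{sec:smallp}

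\begin{theorem}\label{thm:smallp}
For every fractional solution $d$ and every $p\ge1$, the output of
Algorithm~\ref{alg:avg} satisfies
\[
\|U-\D\|_p\le\frac{\cost_p(d)}{1.1^{1/p}-1}\le10.5\,p\,\cost_p(d).
\]
\end{theorem}

\begin{proof}
Fix a block, joined at level $u$. For real $t$, apply Lemma~\ref{lem:block} with
$E=\{e:\D(e)\le t\}$. Up to endpoints, a pair $e$ of the block is a disagreement exactly
when $t$ lies between $\D(e)$ and $u$. Its charge is the probability that $t$ lies
between $\D(e)$ and $Y_e$.

Multiply by $p|t-u|^{p-1}$ and integrate over $t$. The disagreements of $e$ contribute
$|u-\D(e)|^p$. Since $|t-u|\le|u-\D(e)|+|t-\D(e)|$, its charges contribute at most
\[
\E\bigl(|u-\D(e)|+|Y_e-\D(e)|\bigr)^p-|u-\D(e)|^p .
\]
Sum over all blocks and use Minkowski's inequality. With $Z=\|U-\D\|_p$, we obtain
\[
Z^p\le10\bigl((Z+\cost_p(d))^p-Z^p\bigr),
\]
that is, $1.1^{1/p}Z\le Z+\cost_p(d)$. Finally,
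$1.1^{1/p}-1\ge(\ln1.1)/p\ge1/(10.5p)$.
\end{proof}

\section{An algorithm for large $p$}\label{sec:alg}

The second algorithm has an integer parameter $q\ge1000$. From now on,
\[
r=\frac1q,\qquad \kappa=\frac1{8q^3},\qquad \rho=\frac1{256q^4}.
\]
For a species $z$, let
\[
g_t(z)=\max\bigl\{|\Ball_t(y,\rho)| : y\in\Ball_t(z,1/4)\bigr\},
\]
and let the \emph{unit} $M_t(z)$ be the largest power of $2q$ that is at most $g_t(z)$.
Both are non-decreasing in $t$. A family $\cA$ of at least two current clusters is
\emph{eligible at $t$ with center $z$} if
\begin{equation}\label{eq:rule}
d_t(z,A)+d_t(z,B)\le\min\Bigl\{r,\ \kappa\,\frac{|\bigcup\cA|}{M_t(z)}\Bigr\}
\qquad\text{for all distinct }A,B\in\cA .
\end{equation}

\begin{algorithm}[ht]
\caption{Scaled-Linkage$(d,q)$}\label{alg:scaled}
\begin{algorithmic}[1]
\State Start with all species as singleton clusters
\For{$t=\lambda_1,\dots,\lambda_\ell$}
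  \While{some family $\cA$ is eligible at $t$}
    \State Merge all clusters of $\cA$ at level $t$
  \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

Eligibility can be tested in polynomial time. For each $z$, sort the clusters by
$d_t(z,\cdot)$ and guess the last two members of $\cA$. Including every cluster that
precedes both of them preserves~\eqref{eq:rule}.

Distinct members of an eligible family have average distance at most $r$. Merging them
one at a time therefore exhibits Algorithm~\ref{alg:scaled} as an $r$-linkage. For every
real $t$, no subfamily of $P_t$ is eligible at $t$.

\begin{theorem}\label{thm:largep}
Let $p\ge45$ and $q=\lceil10(10/9)^p\rceil$. For every fractional solution $d$, the
output of Algorithm~\ref{alg:scaled} satisfies $\|U-\D\|_p\le490\cost_p(d)$.
\end{theorem}

\section{Analysis of the algorithm for large $p$}\label{sec:analysis}

\subsection{Terminology}

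Fix $\sigma>0$ and $x\ge0$. Let $\Err(y)$ be the number of pairs with
$|U(e)-\D(e)|>y$. Our aim is to bound $\Err(x+10\sigma)$ by a small multiple of
$\Err(x)$, plus a term that the LP pays for.

A pair $e$ is \emph{noisy} if $\Pr[|Y_e-\D(e)|>\sigma]>\rho$, and \emph{quiet}
otherwise. For a quiet pair,
\begin{align}
t\ge\D(e)+\sigma\ &\Longrightarrow\ d_t(e)\le\rho,\label{eq:q1}\\
d_t(e)\le1/2\ &\Longrightarrow\ \D(e)\le t+\sigma\
\Longrightarrow\ d_{t+2\sigma}(e)\le\rho.\label{eq:q2}
\end{align}
A pair is \emph{bad} if it is noisy or $|U(e)-\D(e)|>x$. Let $\nu$ and $\beta$ be the
numbers of noisy and of bad pairs, so $\beta\le\nu+\Err(x)$. Let $X(u)$ and $\Bad(u)$ be
the sets of species forming a noisy pair and a bad pair with $u$, respectively.

A quiet pair is \emph{early} if $U(e)<\D(e)-x-2\sigma$, and \emph{late} if
$U(e)>\D(e)+x+10\sigma$. Every pair counted by $\Err(x+10\sigma)$ is noisy, early or
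late.

\subsection{Tail estimates}

\begin{corollary}\label{cor:tail}
Let $A$ be a node created by time $t$, let $f$ be Lipschitz on $A$ for $d_t$, and let
$\tau$ be at least the mean of $f$. Then $\#\{f>\tau+1/10\}\le\rho\,\#\{f>\tau\}$. In
particular, for any species $u$,
\begin{align}
d_t(u,A)\le\tfrac14\ &\Longrightarrow\
\#\{z\in A:d_t(u,z)>\tfrac12\}\le\rho\,\#\{z\in A:d_t(u,z)>\tfrac14\},\label{eq:up}\\
d_t(u,A)\ge\tfrac18\ &\Longrightarrow\
\#\{z\in A:d_t(u,z)\le\rho\}\le\rho\,\#\{z\in A:d_t(u,z)<\tfrac18\}.\label{eq:down}
\end{align}
\end{corollary}

\begin{proof}
Let $k=\lfloor q/10\rfloor-1$. The values of $f$ differ by at most $1$, so
Lemma~\ref{lem:tail} gives
\[
r\Pr[f>\tau+1/10]\le T(\tau+kr)\le2^{-k}T(\tau)\le2^{-k}\Pr[f>\tau].
\]
For $q\ge1000$ we have $q2^{-k}\le\rho$. For \eqref{eq:up} take $f=d_t(u,\cdot)$ and
$\tau=1/4$. For \eqref{eq:down} take $f=-d_t(u,\cdot)$ and $\tau=-1/8$.
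\end{proof}

\subsection{Early pairs}

\begin{lemma}\label{lem:early}
There are at most $10\rho\beta$ early pairs.
\end{lemma}

\begin{proof}
Fix a block $A\times B$ joined at level $u$. Put $t=u+x+\sigma$, and let $F$ be $d_t$ on
the block. Early pairs have $F>1/2$ by \eqref{eq:q2}, and pairs with $F>\rho$ are bad by
\eqref{eq:q1}. It suffices to prove $\#\{F>1/2\}\le10\rho\,\#\{F>\rho\}$.

Let $\varphi(b)=d_t(b,A)$ for $b\in B$, and call $A\times\{b\}$ a row. By \eqref{eq:up},
the rows with $\varphi\le1/4$ contain at most $\rho\,\#\{F>\rho\}$ pairs with $F>1/2$.
The function $\varphi$ is Lipschitz with mean at most $r$, so
$\#\{\varphi>1/4\}\le\rho\,\#\{\varphi>1/8\}$ by Corollary~\ref{cor:tail}. A row with
$\varphi>1/8$ has at least $(1/8-\rho)|A|\ge|A|/9$ pairs with $F>\rho$. Hence the rows
with $\varphi>1/4$ contain at most $9\rho\,\#\{F>\rho\}$ pairs altogether.
\end{proof}

\subsection{When two close species must be merged}

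Call a cluster $A\in P_t$ \emph{tame for $u$ at $t$} if $d_t(u,A)\le1/8$ and
$|A\cap X(u)|\le\rho|A|$. By \eqref{eq:up} and \eqref{eq:q2}, all but a $2\rho$ fraction
of a tame cluster lies in $\Ball_{t+2\sigma}(u,\rho)$. Thus
\begin{equation}\label{eq:tame}
A\text{ tame for $u$ at $t$}\ \Longrightarrow\ d_{t+2\sigma}(u,A)\le3\rho .
\end{equation}

\begin{lemma}\label{lem:merge}
Let $a\ne b$ be species with $d_s(a,b)\le\rho$, and let $m\ge1$. Suppose that
\begin{itemize}
\item[(i)] $|X(b)|\le\rho m/8$ and $|\Ball_s(b,\rho)|\ge m/2$;
\item[(ii)] $|\Ball_{s+8\sigma}(b,2/5)|<qm$;
\item[(iii)] at each of the times $s+2\sigma$ and $s+6\sigma$, the cluster of $a$ is
tame for $b$ and the cluster of $b$ is tame for $a$.
\end{itemize}
Then $U(a,b)\le s+8\sigma$.
\end{lemma}

\begin{proof}
For $t\in[s,s+8\sigma]$, conditions (i) and (ii) give $m/2\le g_t(b)<qm$. So $M_t(b)$
changes at most once in this interval. Choose $t_0\in\{s,s+4\sigma\}$ such that $M_t(b)$
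has a constant value $M$ on $[t_0,t_0+4\sigma]$. Put $t_1=t_0+2\sigma$ and
$t_2=t_0+4\sigma$. We have $m/(4q)<M<qm$.

By Markov's inequality and (ii), any set $N$ with $d_t(b,N)\le1/5$ for some $t\le t_2$
has $|N|<2qm$. Therefore
\begin{equation}\label{eq:size}
d_t(b,N)\le1/5\text{ for some }t\le t_2\ \Longrightarrow\
\kappa|N|/M\le8\kappa q^2=r .
\end{equation}

\emph{Step 1: if $t\ge t_1$ and $d_t(b,z)\le1/5$, then $M_t(z)\ge M$.}
Let $y$ attain the maximum in $g_{t_0}(b)$. The set $\Ball_{t_0}(y,\rho)$ has at least
$m/2$ elements, so it contains some $y'\notin X(b)$. Since
$d_{t_0}(b,y')\le1/4+\rho$, implication \eqref{eq:q2} gives $d_{t_1}(b,y')\le\rho$.
Hence $d_t(z,y)\le1/5+2\rho\le1/4$, and so $g_t(z)\ge g_{t_0}(b)\ge M$.

\emph{Step 2: a large set that contracts to $b$.}
Let $\cW$ consist of the clusters of $P_{t_1}$ that are tame for $b$ at $t_1$, together
with the cluster of $b$. Let $W=\bigcup\cW$ and $\omega_t=\max_{A\in\cW}d_t(b,A)$. By
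(iii) and \eqref{eq:tame},
\[
a,b\in W,\qquad \omega_{t_1}\le1/8+\rho,\qquad \omega_{t_2}\le4\rho .
\]
The set $\Ball_{t_1}(b,\rho)$ has at least $m/2$ elements. By \eqref{eq:down} and (ii),
at most $\rho qm\le m/8$ of them lie in clusters $A$ with $d_{t_1}(b,A)>1/8$. By (i), at
most $|X(b)|/\rho\le m/8$ of them lie in clusters with $|A\cap X(b)|>\rho|A|$. Thus
$|W|\ge m/4$, and
\begin{equation}\label{eq:slack}
\kappa|W|/M\ge\kappa/(4q)=8\rho .
\end{equation}

\emph{Step 3: clusters that meet $W$ stay near $b$.}
Follow the algorithm from $P_{t_1}$ to $P_{t_2}$, treating the merge of an eligible
family as a single step. We show by induction that every cluster $N$ meeting $W$
satisfies
\begin{equation}\label{eq:inv}
\kappa|N|/M\le r\qquad\text{and}\qquad d_t(b,N)\le\omega_t+\kappa|N\setminus W|/M
\end{equation}
for all $t\in[t_1,t_2]$ by which $N$ has been created. For $N\in\cW$ this follows from
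\eqref{eq:size} and the definition of $\omega_t$.

Suppose that a family $\cA$ with center $z$ is merged into $N$ at level $t'$, and that
$N_0\in\cA$ meets $W$. By induction, $d_{t'}(b,N_0)\le1/8+\rho+r$. By \eqref{eq:rule},
both $d_{t'}(b,z)$ and $d_{t'}(b,N)$ are at most $1/8+\rho+2r\le1/5$. The first part of
\eqref{eq:inv} now follows from \eqref{eq:size}. Step~1 gives $M_{t'}(z)\ge M$, so every
other $N'\in\cA$ has $d_t(N_0,N')\le\kappa|N|/M$ for $t\ge t'$.

Let $w$ be the number of species outside $W$ in the members of $\cA$ that meet $W$. Let
$w'$ be the total size of the remaining members. Members of the first kind have average
distance at most $\omega_t+\kappa w/M$ from $b$. For the remaining members this bound
increases by at most $\kappa|N|/M$. Averaging,
\[
d_t(b,N)\le\omega_t+\frac{\kappa w}M+\frac{w'}{|N|}\cdot\frac{\kappa|N|}M
=\omega_t+\frac{\kappa|N\setminus W|}M .
\]

\emph{Step 4: all of $W$ is merged by $t_2$.}
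Let $\cA$ be the family of clusters of $P_{t_2}$ that meet $W$, and let
$V=\bigcup\cA\supseteq W$. By \eqref{eq:inv}, $d_{t_2}(b,V)\le4\rho+r$, so
$\kappa|V|/M\le r$ by \eqref{eq:size}. For distinct $N,N'\in\cA$, inequalities
\eqref{eq:inv} and \eqref{eq:slack} give
\[
d_{t_2}(b,N)+d_{t_2}(b,N')\le8\rho+\kappa(|V|-|W|)/M\le\kappa|V|/M .
\]
Since $M_{t_2}(b)=M$, the family $\cA$ would be eligible with center $b$ if it had two
members. So it has only one, and $U(a,b)\le t_2$.
\end{proof}

\subsection{Late pairs}

\begin{lemma}\label{lem:late}
There are at most $18\nu/\rho+(4/q+2\rho)\beta$ late pairs.
\end{lemma}

\begin{proof}
For each species $u$, order $S\setminus\{u\}$ by non-decreasing $\D(u,\cdot)$, and let
$\rank_u(v)\ge1$ be the position of $v$. For a late pair $e=\{a,b\}$, name the endpoints
so that $m=\rank_b(a)\ge\rank_a(b)$, and put $s=\D(e)+\sigma$. Then $d_s(a,b)\le\rho$
and $U(e)>s+9\sigma+x$. By \eqref{eq:q2}, every pair $e'$ satisfies
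\begin{equation}\label{eq:bad}
U(e')\ge U(e)\ \text{ and }\ d_{s+8\sigma}(e')\le1/2\ \Longrightarrow\ e'\text{ is bad}.
\end{equation}
One of the three conditions of Lemma~\ref{lem:merge} must fail for $e$. We count the
late pairs by the condition that fails.

\emph{Condition (i).}
By \eqref{eq:q1}, $|\Ball_s(b,\rho)|\ge m-|X(b)|$. So (i) can fail only if
$m<8|X(b)|/\rho$. Since $b$ and $m$ determine $e$, this accounts for at most
$\sum_b8|X(b)|/\rho=16\nu/\rho$ pairs.

\emph{Condition (ii).}
Let $z\in\Ball_{s+8\sigma}(b,2/5)$. It is within $1/2$ of both $a$ and $b$ at time
$s+8\sigma$. By the ultrametric inequality, one of $U(a,z)$ and $U(b,z)$ is at least
$U(e)$. Hence $z\in\Bad(a)\cup\Bad(b)$ by \eqref{eq:bad}. If (ii) fails, we can
therefore write $e=\{u,v\}$ with $|\Bad(u)|\ge qm/2\ge q\rank_u(v)/2$. This accounts for
at most $\sum_u2|\Bad(u)|/q=4\beta/q$ pairs.

\emph{Condition (iii).}
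We can write $e=\{u,v\}$ so that, at some time $t_v\in\{s+2\sigma,s+6\sigma\}$, the
cluster $A_v$ of $v$ is not tame for $u$. Fix $u$. We count the species $v$ for each of
the two possible reasons. Note that the sets $A_v$ form a laminar family.

First consider those $v$ with $|A_v\cap X(u)|>\rho|A_v|$. The maximal sets among their
$A_v$ are disjoint, so they have total size at most $|X(u)|/\rho$. Over all $u$, this
gives at most $2\nu/\rho$ pairs.

Next consider those $v$ with $d_{t_v}(u,A_v)>1/8$, and let $A$ be a maximal set among
their $A_v$. Among those with $A_v\subseteq A$, let $v^*$ have the largest time
$t^*=t_{v^*}$. Clusters only grow, so $A_{v^*}=A$. Every such $v$ has
$d_{t^*}(u,v)\le\rho$. By \eqref{eq:down}, their number is at most $\rho$ times the
number of $z\in A$ with $d_{t^*}(u,z)<1/8$. Each of these $z$ has
$U(v^*,z)\le t^*<U(u,v^*)$, and hence $U(u,z)=U(u,v^*)$. So $z\in\Bad(u)$, by
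\eqref{eq:bad} applied to the late pair $\{u,v^*\}$. Summing over the disjoint sets $A$,
and then over $u$, gives at most $2\rho\beta$ pairs.
\end{proof}

\subsection{Approximation factor}

\begin{proof}[Proof of Theorem~\ref{thm:largep}]
For $p\ge45$ we have $1000\le q\le10.01\,(10/9)^p$. Lemmas~\ref{lem:early}
and~\ref{lem:late} give
\[
\Err(x+10\sigma)\le\nu+\frac{18\nu}\rho+\Bigl(\frac4q+12\rho\Bigr)\bigl(\nu+\Err(x)\bigr)
\le\frac{20\nu}\rho+\frac5q\Err(x).
\]
Also $\nu\le\rho^{-1}\sum_e\Pr[|Y_e-\D(e)|>\sigma]$. The algorithm depends on neither
$x$ nor $\sigma$. So for every $y>0$ we may take $x=0.9y$ and $\sigma=y/100$, which gives
\[
\Err(y)\le\frac{20}{\rho^2}\sum_e\Pr\bigl[|Y_e-\D(e)|>y/100\bigr]+\frac5q\Err(0.9y).
\]
Multiply by $py^{p-1}$ and integrate over $y>0$:
\[
\|U-\D\|_p^p\le\frac{20}{\rho^2}\,100^p\cost_p(d)^p
+\frac5q\Bigl(\frac{10}9\Bigr)^p\|U-\D\|_p^p .
\]
The last coefficient is at most $1/2$. Since $\rho^{-2}=2^{16}q^8$, we conclude that
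\[
\|U-\D\|_p\le100\Bigl(\frac{10}9\Bigr)^8\bigl(40\cdot2^{16}\cdot10.01^8\bigr)^{1/p}\cost_p(d)
\le232.4\cdot2.1\cdot\cost_p(d)\le490\cost_p(d).\qedhere
\]
\end{proof}

\section{From the LP to ultrametrics and tree metrics}\label{sec:red}

In this section we prove Theorem~\ref{thm:main}.

\subsection{Ultrametrics}

For $p=1$, an $\alpha$-approximation for Hierarchical Correlation Clustering yields an
$\alpha$-approximation for ultrametrics (see~\cite[Section~7]{CDKPT}, which
follows~\cite{AC,HKM}). So Theorem~\ref{thm:hcc} gives the factor $10$.

For general $p$ we must choose the levels. Compute an optimal $L_\infty$
ultrametric~\cite{FKW}, and let $\Delta$ be its $L_\infty$ error. The optimal $L_p$
error satisfies $\Delta\le\OPT\le n^{2/p}\Delta$. If $\Delta=0$ or $p\ge2\log_2n$, this
ultrametric is already a $2$-approximation.

Otherwise put $h=\Delta/(200n^2)$. As levels, take the positive multiples of $h$ that
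lie within $n^2\Delta+h$ of some input distance. There are $O(n^6)$ of them. Rounding the
distances of an optimal ultrametric up to multiples of $h$ gives an ultrametric whose
distances are levels. Its error is at most $\OPT+n^2h\le1.005\,\OPT$.

In the variables $\Pr[Y_e=\lambda_i]$, the LP objective has the non-negative
coefficients $|\lambda_i-\D(e)|^p$. As $p=O(\log n)$, we can approximate them within a
factor $1.001$ by rationals of polynomial length. Solving the resulting LP gives a
fractional solution with $\cost_p(d)\le1.01\,\OPT$.

Apply Theorem~\ref{thm:smallp} if $p<45$, and Theorem~\ref{thm:largep} otherwise. The
resulting factor $\alpha$ is at most $10.61p$ in the first case and at most $495$ in the
second. For $p=2$ it is $1.01/(\sqrt{1.1}-1)<20.7$.

\subsection{Tree metrics}

Given numbers $0\le b_i\le\gamma$ for $i\in S$, call an ultrametric $R$
\emph{restricted} if $\max\{b_i,b_j\}\le R(i,j)\le\gamma$ for all $i\ne j$. We use the
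following theorem of Agarwala et al.~\cite{ABFPT}, in the form stated
in~\cite[Section~8]{CDKPT}. For any $p$, a polynomial time $\alpha'$-approximation for
$L_p$-fitting restricted ultrametrics gives a polynomial time $3\alpha'$-approximation
for $L_p$-fitting trees with non-negative edge lengths.

As in~\cite{CDKPT}, we handle the restrictions by clamping. Let $\D'$ be obtained by
moving each $\D(i,j)$ to the nearest point of $[\max\{b_i,b_j\},\gamma]$. Compute an
$\alpha$-approximate ultrametric for $\D'$, and clamp it in the same way to get $U$.
Taking the maximum with $\max\{b_i,b_j\}$ and the minimum with $\gamma$ both preserve the
ultrametric inequality, and neither increases the error relative to $\D'$.

Every restricted $R$ satisfies $|R-\D|=|R-\D'|+|\D'-\D|$ on each pair. Therefore
\[
\|U-\D\|_p\le\alpha\|R-\D'\|_p+\|\D'-\D\|_p\le(\alpha+1)\|R-\D\|_p .
\]
For $p=1$ the middle expression is at most $\alpha\|R-\D\|_1$. We obtain the factor
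$3(\alpha+1)$ in general, and $3\alpha$ for $p=1$.

Finally, contract the edges of length zero, and move any species that now coincide to
new pendant leaves. If species coincide, the error is positive, because $\D>0$.
Sufficiently short pendant edges thus add at most $\varepsilon$ to the approximation
factor. Substituting the values of $\alpha$ proves Theorem~\ref{thm:main}. \qed

\section{The integrality gap does not tend to 1}\label{sec:gap}

We prove Theorem~\ref{thm:gap}. The instance has many stages, and each stage forces an
ultrametric to cut a new small fraction of certain expensive pairs. The LP pays for such
a fraction only once.

\paragraph{The instance.}
Let $k$ be the smallest even integer with $k\ge1.5^{p/4}$. There is an absolute constant
$\eta\in(0,1]$ such that arbitrarily large cubic graphs have edge expansion at least
$\eta$~\cite{HLW}. Take one with $n_0\ge12k\cdot20^p$ vertices, called \emph{branch}
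vertices, and replace each edge by a path of $k$ edges. The resulting graph $G$ is
bipartite, with sides $0$ and $1$. Its edge set $E$ has size $3kn_0/2$. Put
$J=\lceil6k/\eta\rceil$.

The species are the tuples $(e_J,\dots,e_1,i,c)\in E^J\times[N]\times\{0,1\}$, with $N$
chosen below. Two species that differ only in $c$ are \emph{twins}. There are
$H=N|E|^J$ twin pairs. At \emph{stage} $j\in[J]$, place a species in the copy of $G$
indexed by $(e_J,\dots,e_{j+1})$, at the endpoint of $e_j$ on side $c$. The species at
one vertex of one copy form a \emph{group}. A group has size $2N_j$ or $3N_j$, where
$N_j=N|E|^{j-1}$.

Let $x^{(j)}$ be $\min\{1,\operatorname{dist}_G/k\}$ within a copy and $1$ between
copies. Let $x^{(0)}$ be $1/k$ on twins and $1$ on all other pairs, and let
$x^{(J+1)}=0$. These pseudometrics are non-increasing in $j$. Indeed, twins have distance
$1/k$ at every stage. For $1\le j<J$, two species in one stage-$j$ copy have
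$x^{(j+1)}=0$ if they are on the same side, and $x^{(j+1)}=1/k\le x^{(j)}$ otherwise.

Put $\tau_j=N_j^{-1/p}$, so that $\tau_{j+1}\le\tau_j/20$. Put $w=0.9k^{-1/p}$, and
choose $N$ so large that $w\ge2p\tau_1$. The levels are $s_0=1$, $s_1=1+w$, and
$s_{j+1}=s_j+\tau_j$ for $j\in[J]$. The fractional solution $d$ equals $x^{(j)}$ at level
$s_j$. Twins get $\D=s_0$. For any other pair $e$, let $j$ be the least index with
$x^{(j)}(e)<1$. Set $\D(e)=s_j$ if $x^{(j)}(e)=0$, and $\D(e)=s_j+\tau_j/2$ otherwise.

\paragraph{The fractional cost.}
A twin pair contributes at most $(w+2\tau_1)^p/k\le3w^p/k$ to $\cost_p(d)^p$. Another
pair contributes nothing if $\D(e)=s_j$, and at most $(0.6\tau_j)^p$ if
$\D(e)=s_j+\tau_j/2$. At most $3k$ vertices of $G$ are at distance less than $k$ from a
given vertex, so stage $j$ has at most $9kN_jH$ pairs of the latter kind. Hence
\[
\cost_p(d)^p\le H\bigl(3\cdot0.9^p/k^2+9kJ\cdot0.6^p\bigr)=O\bigl(H\cdot0.9^p/k^2\bigr).
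\]

\paragraph{The integral cost.}
Let $U$ be an ultrametric and $Z=\|U-\D\|_p^p$. At stage $j$, consider the classes of
the relation $U\le s_j+0.9\tau_j$. Label each vertex of each copy by the class containing
a strict majority of its group. If there is no such class, use a new label. A species is
\emph{stray} if it is not in a majority class of its group. A copy is \emph{collapsed} if
more than half of its branch vertices have the same label.

A stray species is separated from at least $N_j$ members of its group, and each such
pair has $\D\le s_j$. So there are at most $2Z/0.9^p$ stray species at stage $j$.

Species at distinct branch vertices of a copy have $\D\ge s_{j+1}$. A collapsed copy
therefore contributes at least $\frac18n_0^2N_j^2(0.1\tau_j)^p\ge|E|N_j$ to $Z$, and
$|E|N_j$ is its number of twin pairs.

Call a twin pair \emph{spoiled} if at some stage it contains a stray species or lies in
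a collapsed copy. By the last two paragraphs, at most $3JZ/0.9^p$ twin pairs are spoiled.
If more than $H/4$ are spoiled, then $Z\ge0.9^pH/(12J)$.

Suppose instead that at most $H/4$ are spoiled. Mark all edges of collapsed copies, and
all edges whose endpoints have different labels. By expansion, at least an $\eta/(3k)$
fraction of the edges of every copy is marked. Choose a random twin pair by revealing
$e_J,\dots,e_1$ in turn. It avoids all marked edges with probability at most
$(1-\eta/(3k))^J<1/4$. So at least $H/2$ twin pairs are unspoiled and use a marked edge.
Each of them has $U>s_1$, and hence $Z\ge Hw^p/2$.

In both cases $Z=\Omega(H\cdot0.9^p/k)$. Thus
$\|U-\D\|_p/\cost_p(d)\ge\Omega(k)^{1/p}$, and the right side tends to
$1.5^{1/4}>1.1$ as $p\to\infty$. \qed

\section{Conclusion}

Tree metrics and ultrametrics can be fitted within one absolute constant factor in all
$L_p$ norms. This includes the least squares problem left open in~\cite{CDKPT}. We do not
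claim that our constants are optimal. Theorem~\ref{thm:gap} limits the standard LP only,
and it remains open whether another method achieves a factor tending to $1$ for
ultrametrics as $p$ grows. It would also be interesting to know whether the stronger
relaxations used for correlation clustering can bring the factor $10$ down further.

\end{document}
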